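\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}{Remark}[section]

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Xx}{\mathcal X}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\Bb}{\mathcal B}
\newcommand{\sg}{\mathsf g}
\newcommand{\sv}{\mathsf v}
\newcommand{\su}{\mathsf u}
\newcommand{\sU}{\mathsf U}
\newcommand{\bU}{\overline U}
\newcommand{\bz}{\mathbf z}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
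\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Error estimate for explicit FV schemes with curved shocks]
{Error estimate for time-explicit finite volume approximation of curved
shocks in systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider time-explicit finite volume schemes, run at a fixed CFL number,
for general strictly hyperbolic systems in one space dimension. We prove that
they converge at the rate $h^{1/2}$ in $L^1$ to piecewise smooth solutions
containing sufficiently weak noninteracting shocks of variable speed. No bound
on the numerical solution is assumed. Every admissible CFL number is allowed
when the shock curves are of finite type, and most are allowed for arbitrary
smooth moving shocks. The result applies to the Rusanov and Lax--Friedrichs
schemes for the full Euler equations. A curved shock resonates with the mesh
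whenever its speed is rational. We construct the oscillations created in this
way, and show that the part which escapes from the shock has small total energy.
\end{abstract}

\maketitle

{\small {\bf Keywords.} Hyperbolic systems, finite volume scheme, shock waves,
resonance, error estimate

{\bf AMS subject classification.} 35L65, 35L67, 65M08, 65M12, 65M15}

\section{Introduction}

Our purpose is to prove an \emph{a priori} error estimate for fully discrete
finite volume approximations of systems of conservation laws when the exact
solution contains curved shocks. The proof compares the numerical solution with
a reference solution which includes the oscillations that such shocks generate
on a mesh.

Let us first recall what is known. For scalar equations, monotone schemes on
uniform grids converge at the rate $h^{1/2}$ in $L^1$, as shown by
N.~N.~Kuznetsov \cite{Ku}; see also \cite{EY} for piecewise smooth solutions and
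the Lax--Wendroff scheme. For systems, V.~Jovanovi\'c and C.~Rohde \cite{JR}, and
C.~Canc\`es, H.~Mathis and N.~Seguin \cite{CMS} for explicit schemes, obtained the
rate $h^{1/4}$ in $L^2$ by the relative entropy method. They treat
multidimensional unstructured meshes, but the exact solution must be Lipschitz
continuous and the numerical solution must stay in a bounded set.

In the presence of shocks, the theory for systems is essentially
one-dimensional. J.~Goodman and Z.~Xin \cite{GX} justified the vanishing
viscosity limit for piecewise smooth solutions with weak noninteracting shocks.
General data of small variation are covered for the Glimm scheme \cite{Gl}, for
vanishing viscosity \cite{BB} and for the semi-discrete upwind scheme \cite{Bi}.
For fully discrete conservative schemes, convergence is known for some
$2\times2$ systems by compensated compactness, without a rate \cite{DiP,DCL}, and
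for systems with straight wave curves \cite{LT,BJ}. For general systems it is
described in \cite{BCS} as a major open problem.

The obstruction is a resonance between the shock and the mesh. It is already
visible for shocks of constant speed. Discrete profiles and their stability
have been studied for standing shocks or rational speeds \cite{MR,LX,Co}, and by
T.-P.~Liu and S.-H.~Yu \cite{LY} for Diophantine speeds. In general they do not
depend continuously on the speed in $BV$, see \cite{Se}. A.~Bressan,
H.~K.~Jenssen and P.~Baiti \cite{BJB} explained the mechanism. If the speed, in
cells per time step, is at a small distance $\omega$ from a given rational
number, the shock is followed by an oscillating tail of amplitude $\omega$ and
length $\omega^{-2}$. By letting the speed vary, they showed that the Godunov
scheme admits no uniform $BV$ bound. A curved shock passes through a dense set of
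rational speeds, so no arithmetic condition on the speed can exclude this
phenomenon.

We prove here a fully discrete counterpart of the theorem of Goodman and Xin.
To our knowledge, it is the first convergence result at a fixed CFL number for
general systems and shocks of variable speed. It does not settle the problem for
all data of small variation: the shocks must be weak and must not meet, and the
mesh is uniform.

Several tools are borrowed. Inner and outer approximations are combined as in
\cite{GX}. The use of potentials and characteristic variables in a shock layer
goes back to \cite{Go}. Our interaction functionals are of the type used in
\cite{Gl,BB}. The shift of the shock, together with a weighted Poincar\'e
inequality, is the method of \cite{KV,KVW}. The new ingredient is the
construction of the tail through the resonances.

\subsection{Hyperbolic systems and piecewise smooth solutions}

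We consider
\begin{equation}\label{eq:P}
\p_tu+\p_xf(u)=0,
\end{equation}
where $f$ is smooth on an open convex set $\mathcal O\subset\R^m$ and $A=Df$ has
real eigenvalues $\lambda_1<\dots<\lambda_m$. We denote by $r_i,l_i$ dual bases of
right and left eigenvectors, and by $R$ the matrix with columns $r_i$. No entropy
is needed. We fix a compact set $\Omega\subset\mathcal O$.

A genuinely nonlinear family $p$ is normalized by $D\lambda_p\,r_p=1$. By
\cite{Lax}, its weak admissible shocks $(u_-,u_+,\sigma)$ are given by
\begin{equation}\label{eq:Lax}
u_+=u_-+\rho\,\mathbf r(u_-,\rho),\qquad \sigma=\lambda_p(u_-)-\rho,\qquad \rho>0,
\end{equation}
where $\mathbf r$ is smooth and $\mathbf r(u,0)=-2r_p(u)$.

\begin{Def}
Let $M\ge2$ be an integer. A weak solution $u:[0,1]\times\R\to\Omega$ of
\eqref{eq:P} belongs to $\mathcal C_M$ if there are between $1$ and $M$ smooth
curves $x=\gamma(t)$, $0\le t\le1$, at mutual distance at least $1/M$, such that:
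\begin{enumerate}[(i)]
\item on each component of their complement, $u$ is $C^\infty$ up to the boundary
and $|\p_xu|\le M$; moreover $u$ is constant for $x<-M$ and for $x>M$;
\item each curve is a shock \eqref{eq:Lax} of a genuinely nonlinear family.
\end{enumerate}
We denote by $\delta(u)$ the largest value of $\rho$ on these curves.
\end{Def}

The shocks may belong to any families and have very different strengths. The
solution need not be close to a constant.

\subsection{Definition of the time-explicit finite volume scheme}

The cells have length $h$ and centers $jh$, $j\in\Z$, and the ratio $\Delta t/h$
is fixed. Changing units, we take $\Delta t=h$ and final time $1$. We put
$t_n=nh$. The scheme is
\begin{equation}\label{eq:scheme}
u_j^{n+1}=\Hh(u_{j-1}^n,u_j^n,u_{j+1}^n)
:=u_j^n-G(u_j^n,u_{j+1}^n)+G(u_{j-1}^n,u_j^n),
\end{equation}
and the $u_j^0$ are the cell averages of $u(0,\cdot)$. The function
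$u^h(t_n,\cdot)$ equals $u_j^n$ in the $j$-th cell. For a function or a sequence
$U$, we write $\Hh U(x)=\Hh(U(x-1),U(x),U(x+1))$.

The numerical flux $G$ is smooth near the diagonal of $\mathcal O^2$, and
$G(u,u)=f(u)$. We assume that on $\mathcal O$
\begin{equation}\label{eq:CFL}
\begin{gathered}
\p_1G(u,u)\,r_i=\alpha_ir_i,\qquad \p_2G(u,u)\,r_i=-\beta_ir_i,\\
\alpha_i>0,\qquad\beta_i>0,\qquad\alpha_i+\beta_i<1 .
\end{gathered}
\end{equation}
Then $\lambda_i=\alpha_i-\beta_i$, and the numerical viscosity
$\nu_i=\frac12(\alpha_i+\beta_i-\lambda_i^2)$ is positive.

\begin{Rem}
The Rusanov flux $\frac12(f(u)+f(v))-\frac c2(v-u)$ with a constant $c$ satisfies
\eqref{eq:CFL} if $|\lambda_i|<c<1$. So does the HLL flux with constant speeds
$-1<c_-<0<c_+<1$ such that $c_-<\lambda_i<c_+$. Two steps of the staggered
Lax--Friedrichs scheme form a scheme \eqref{eq:scheme} with
$\alpha_i=\frac14(1+\lambda_i)^2$ and $\beta_i=\frac14(1-\lambda_i)^2$, which is
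covered when $|\lambda_i|<1$. The Godunov flux is not covered.
\end{Rem}

\subsection{Error estimate and organization of the paper}

We ask that each shock curve satisfy \emph{one} of the following conditions.
\begin{enumerate}[(A)]
\item $\ddot\gamma=\varphi\,\mathsf P$, where $\mathsf P$ is a polynomial of degree
at most $M$, possibly zero, and $1\le\varphi\le M$.
\item $|\{t\in[0,1]:\dist(k\dot\gamma(t),\Z)\le r\}|\le Mk^3r$ for all integers
$k\ge1$ and all $r>0$.
\end{enumerate}
If $\delta(u)$ is small in terms of $M$, we obtain
$$
\max_{t_n\le1}\|u^h(t_n)-u(t_n)\|_{L^1(\R)}\le Ch^{1/2}.
$$
The full statement is Theorem~\ref{thm:main}. It implies the rate $h^{1/4}$ in
$L^2$ found in \cite{CMS} for solutions without shocks.

\begin{Rem}
Condition (A) does not depend on $\Delta t/h$. It holds for some $M$ if
$\ddot\gamma$ has no zero of infinite order, and for every analytic curve. We
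shall see that $\ddot\gamma=-D\lambda_p(A-\lambda_p)\p_xu_-+O(\rho)$. Hence (A)
holds, uniformly as $\rho\to0$, for any shock along which the first term stays
away from zero.
\end{Rem}

\begin{Rem}
Condition (B) holds for any moving shock and most time steps. Indeed, write
$\dot\gamma=\varsigma V$, where $V$ is the speed in the original units and
$\varsigma=\Delta t/h$ varies in a compact subset of $(0,\infty)$. Assume that $V$
does not vanish. Let $V^*$ be the maximal function of the image of Lebesgue
measure by $V$. The left-hand side of (B) is at most
$\frac{Cr}k\sum_{|l|\le2k}V^*(l/(k\varsigma))$ for $r\le\frac12$. The set
$\{V^*\ge cMk^3\}$ has measure $O(M^{-1}k^{-3})$ by the Hardy--Littlewood
inequality, and it avoids a neighborhood of $0$ when $M$ is large. Summing over
$l$ and $k$, we find that (B) fails only for a set of ratios $\varsigma$ of measure
$O(1/M)$.
\end{Rem}

Section~\ref{sec:stab} contains two stability lemmas and the main theorem. In
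Section~\ref{sec:layer} we construct an approximate shock profile and measure
the resonances along a shock curve. The defect of this profile is small, but it
does not vanish with $h$ and it acts during $1/h$ steps. It is cancelled in
Section~\ref{sec:tail} by a tail, up to a residual which is square summable in
time uniformly in $h$. The energy estimate of Section~\ref{sec:error} absorbs
this residual.

The constants $C,c>0$ depend only on $f,G,\Omega,M$ and on an integer $N$, which
will be fixed in terms of $M$. We take $\delta=\delta(u)$ small in terms of these
data, and then $h$ small in terms of $u$. The constant in $O_u(\cdot)$ may depend
on $u$. We write $\jb y=1+|y|$ and $\Delta\varphi(x)=\varphi(x)-\varphi(x-1)$.

\section{Nonlinear stability}\label{sec:stab}

\subsection{Characteristic energies around a constant state}

For $U$ near $\Omega$ and a triple $\bz=(z^-,z,z^+)$ of small vectors, we set,
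with $R=R(U)$,
$$
H(U;\bz)=R^{-1}\big[\Hh(U+Rz^-,U+Rz,U+Rz^+)-U\big].
$$
We also put $|\nabla z|=|z^+-z|+|z-z^-|$, $\mathsf b(z)=\sum_{i\ne k}|z_iz_k|$ and
$$
Q_i=(1-\alpha_i-\beta_i)\big[\alpha_i(z_i-z_i^-)^2+\beta_i(z_i^+-z_i)^2\big]
+\alpha_i\beta_i(z_i^+-z_i^-)^2 .
$$

\begin{Lem}\label{lem:frozen}
There are smooth functions $\tilde\alpha_i(U,z)$, $\tilde\beta_i(U,z)$, equal to
$\alpha_i(U)$, $\beta_i(U)$ at $z=0$, such that
$\Phi_i(U;z,z^+)=\tilde\alpha_i(U,z)z_i^2-\tilde\beta_i(U,z^+)(z_i^+)^2$ satisfies
$$
H_i^2-z_i^2+\Phi_i(U;z,z^+)-\Phi_i(U;z^-,z)
=-Q_i+O\big(|\bz||\nabla z|^2+\mathsf b(z)|\nabla z|\big).
$$
\end{Lem}

\begin{proof}
Up to a constant, the $i$-th component of the flux is
$\alpha_iz_i-\beta_iz_i^++\mathcal N_i(z,z^+)$, with $\mathcal N_i$ vanishing to
second order. The linear part of $H_i$ is the mean of $z_i^-,z_i,z_i^+$ for the
weights $\alpha_i,1-\alpha_i-\beta_i,\beta_i$, and $Q_i$ is the variance. This
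proves the identity when $\mathcal N_i=0$.

Up to $O(|\bz||\nabla z|^2)$, the nonlinear part adds to $H_i^2$ the quantity
$$
-z_i\varphi^1(z)(z-z^-)-z_i\varphi^2(z)(z^+-z),\qquad
\varphi^l(z)=2\p_l\mathcal N_i(z,z).
$$
Let $(\mathbf e_i)$ be the canonical basis, and put
$$
\Psi^l(z)=\int_0^{z_i}t\,\varphi^l_i(t\mathbf e_i)\,dt
+\sum_{k\ne i}z_i\,\varphi^l_k(z_i\mathbf e_i)\,z_k .
$$
Then $\Psi^l/z_i^2$ is smooth and vanishes at $0$, and
$D\Psi^l=z_i\varphi^l+O(\mathsf b(z))$. It therefore suffices to add
$\Psi^1(z)+\Psi^2(z^+)$ to the flux $\alpha_iz_i^2-\beta_i(z_i^+)^2$.
\end{proof}

\subsection{Transversal estimates}

A \emph{density} is a family $e_j^n\ge0$, $0\le n\le n_1\le1/h$, together with
coefficients $\alpha_j^n,\beta_j^n\ge0$ of sum at most $1$. Its \emph{source}
$\mathsf s$ is defined by
$$
e_j^{n+1}=\alpha_{j-1}^ne_{j-1}^n+(1-\alpha_j^n-\beta_j^n)e_j^n
+\beta_{j+1}^ne_{j+1}^n+\mathsf s_j^n .
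$$
Its \emph{velocity} is $\alpha_j^n-\beta_j^n$ and its \emph{mass} is
$\mathsf m=\sum_je_j^0+\sum_{n,j}|\mathsf s_j^n|$.

\begin{Lem}\label{lem:trans}
Let $0<\varsigma\le1$ and let $h$ be small in terms of $\varsigma$.
\begin{enumerate}[(i)]
\item Let $|Y_{n+1}-Y_n|\le2$. Assume that the velocity minus $Y_{n+1}-Y_n$ has a
fixed sign and modulus at least $\varsigma$ wherever $e_j^n\neq0$ and
$|j-Y_n|\le h^{-1/2}$. Then
$\sum_n\sum_{|j-Y_n|\le3}e_j^n\le C\varsigma^{-2}\mathsf m$.
\item Assume that the velocity of $e$ at $(n,j)$ exceeds that of $\tilde e$ at
$(n,j')$ by at least $\varsigma$ whenever $|j-j'|\le h^{-1/2}$. Then
$\sum_{n,j}e_j^n\tilde e_j^n\le C\varsigma^{-2}\mathsf m\tilde{\mathsf m}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume that the sign in (i) is positive. Let
$\Theta(l)=\min(1,e^{-c_1\varsigma(l+3)})$ with $c_1$ small, and let $X$ be a random
variable with $|X|\le3$. If $\mathbb EX\ge\varsigma$, then
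$\mathbb Ee^{-c_1\varsigma X}\le1-c\varsigma^2$, whence
$\mathbb E\Theta(l+X)\le\Theta(l)-c\varsigma^2\mathbf 1_{|l|\le3}$. If
$|l|>h^{-1/2}$, then $\mathbb E\Theta(l+X)\le\Theta(l)+h$ whatever the mean. Since
$\sum_je_j^n\le\mathsf m$, the increment of $\sum_j\Theta(j-Y_n)e_j^n$ in one step
is at most
$$
-c\varsigma^2\sum_{|j-Y_n|\le3}e_j^n+h\mathsf m+\sum_j|\mathsf s_j^n| .
$$
Summation gives (i). For (ii), argue in the same way with
$\sum_{j,j'}\Theta(j-j')e_j^n\tilde e_{j'}^n$.
\end{proof}

Our main result is the following.

\begin{Thm}\label{thm:main}
Assume \eqref{eq:CFL}. For every $M$ there are $\delta_0,C>0$, depending only on
$f,G,\Omega,M$, with the following property. Let $u\in\mathcal C_M$ with
$\delta=\delta(u)\le\delta_0$, and let each shock curve satisfy (A) or (B). Then
there is $h_0(u)>0$ such that, for $h\le h_0(u)$, the scheme \eqref{eq:scheme} is
well defined for $t_n\le1$ and
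$$
\|u^h(t_n)-u(t_n)\|_{L^1(\R)}\le C\sqrt{\delta h},\qquad
\|u^h(t_n)-u(t_n)\|_{L^\infty(\R)}\le C\sqrt\delta .
$$
Outside a neighborhood of the shocks of width $O_u(\sqrt h)$, the error in $L^2$
is also at most $C\sqrt{\delta h}$.
\end{Thm}

\section{Shock layers and their resonances with the mesh}\label{sec:layer}

In Sections~\ref{sec:layer} and~\ref{sec:tail} we fix one shock, with family $p$,
curve $\gamma$ and traces $u_\pm(t)$. We put $\eps=\max_t\rho(t)$. The notation
$X\lesssim Y$ means $X\le C\eps^{-C'}Y$, where \emph{the exponent $C'$ depends
only on $M$, and not on $N$}.

Since $\dot u_\pm=-(A(u_\pm)-\dot\gamma)\p_xu_\pm$, we have
$l_p(u_-)(\dot u_+-\dot u_-)=O(\rho)$. By \eqref{eq:Lax}, this quantity equals
$(-2+O(\rho))\dot\rho+O(\rho)$. Hence $|\dot\rho|\le C\rho$, and therefore
\begin{equation}\label{eq:rho}
c\eps\le\rho\le\eps,\qquad|\ddot\gamma|\le C,\qquad
(A(u_-)-\dot\gamma)(\p_xu_+-\p_xu_-)=O(\eps).
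\end{equation}

\subsection{Approximate profiles}

Let $\kappa=\rho/(2\nu_p(u_-))$. We denote by $\mathcal A$ the set of smooth
functions of $(u_-,\rho,X)$, with $\rho$ near $0$ and $X\in\R$, which are
$O(e^{-|X|})$ together with all their derivatives.

\begin{Lem}\label{lem:profile}
For every $N$ there are $U_1,F_1\in\mathcal A$ such that
$$
\bU(y)=u_-+\tfrac12(1+\tanh\kappa y)(u_+-u_-)+\rho^2U_1(\kappa y),\qquad
F_0(y)=\rho^NF_1(\kappa y)
$$
satisfy $\Hh\bU(y)-\bU(y-\sigma)=\Delta F_0(y)$.
\end{Lem}

\begin{proof}
We look for $\bU(y)=\int_{y-1/2}^{y+1/2}P$. The equation then holds with
$F_0=-\Upsilon(\cdot+\frac12)$, where
$$
\Upsilon(y)=G\big(\bU(y-\tfrac12),\bU(y+\tfrac12)\big)-\int_{y-\sigma}^yP
-f(u_-)+\sigma u_- .
$$
We take $P=u_-+\frac12(1+\tanh X)(u_+-u_-)$ modulo $\rho^2\mathcal A$, with
$X=\kappa y$. Then $\Upsilon\in\mathcal A$ by the Rankine--Hugoniot relation. Up to
terms containing two $y$-derivatives,
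$$
\Upsilon=f(P)-f(u_-)-\sigma(P-u_-)
-\tfrac12\big[(\p_1G-\p_2G)(P,P)-\sigma^2\big]\p_yP .
$$
Evaluate the eigenvectors at $u_-$ and put $V=-\rho(1+\tanh X)$. We have
$\Upsilon\in\rho^2\mathcal A$. The term of order $\rho^2$ in $l_p\Upsilon$ is
$\rho V+\frac12V^2-\nu_p\p_yV=0$.

Suppose that $\Upsilon\in\rho^j\mathcal A$ and $l_p\Upsilon\in\rho^{j+1}\mathcal A$
for some $j\ge2$, and add $\rho^j\sum\varphi_i(X)r_i$ to $P$. For $i\ne p$, this
changes $l_i\Upsilon$ by $\rho^j(\lambda_i-\lambda_p)\varphi_i$ modulo
$\rho^{j+1}\mathcal A$, which determines $\varphi_i$. It changes $l_p\Upsilon$ by an
element of $\rho^{j+1}\mathcal A$, in which $\varphi_p$ enters at leading order
through $-\rho^{j+1}(\frac12\varphi_p'+\varphi_p\tanh X)$. For $g\in\mathcal A$, the
equation $\frac12\varphi'+\varphi\tanh X=g$ has the solution
$2\sech^2X\int_0^Xg\cosh^2\in\mathcal A$. We can thus replace $j$ by $j+1$.
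\end{proof}

We write $\bU(t,y)$ and $F_0(t,y)$ for the functions attached to the shock at
time $t$. We shall use
\begin{equation}\label{eq:Ubar}
\begin{gathered}
\p_y\bU=-\rho\kappa\sech^2(\kappa y)\,r_p(u_-)+O(\eps^3e^{-\kappa|y|}),\qquad
\p_y^2\bU=O(\eps^3e^{-\kappa|y|}),\\
\dot\gamma-\lambda_p(\bU)=\rho\tanh\kappa y+O(\eps^2).
\end{gathered}
\end{equation}

\subsection{Resonance scales}

Let $\Gamma_n=\gamma(t_n)/h$ and $\sigma_n=\Gamma_{n+1}-\Gamma_n$. For the last index
we put $\sigma_n=\dot\gamma(1)$. A \emph{scale} is a sequence $1\le L(n)\le1/h$ such
that
\begin{equation}\label{eq:scale}
|L(n)-L(n')|\le C|n-n'|,\qquad
L(n')\ge cL(n)\Big\langle\frac{n-n'}{L(n)}\Big\rangle^{-2M-2}.
\end{equation}
The maximum of two scales and the square root of a scale are scales. The ratios
$(L(n)/L(n'))^{\pm1}$ are bounded by a power of $\jb{(n-n')/L(n)}$, and also by a
power of $\jb{(n-n')/L(n')}$, up to a constant.

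The next lemma is the only place where (A) or (B) is used. The scale $L_k$ will
be the length of the tail of the $k$-th harmonic, and $\eta_k$ the amplitude of
the waves which escape from it.

\begin{Lem}\label{lem:res}
For each $k\in\Z$ there are a scale $L=L_k$ and a sequence
$\eta=\eta_k\ge h^{1/2}$ such that, with $\varpi=L^{-1/2}$ and
$\omega(n)=\dist(k\sigma_n,\Z)$:
\begin{enumerate}[(a)]
\item $\omega\le\varpi$, and $\eta\ge\varpi/2$ whenever $\omega\le\varpi/2$;
\item $\min(1,|k||\sigma_{n'}-\sigma_n|)\le
C\eta(n)\frac{|n-n'|}{L(n)}\big\langle\frac{n-n'}{L(n)}\big\rangle^M$;
\item $\sum_n\eta(n)^2\le C\jb k^4$.
\end{enumerate}
All constants are independent of $k$ and $h$.
\end{Lem}

\begin{proof}
For $k=0$ take $L=1/h$ and $\eta=h^{1/2}$. By symmetry, let $k\ge1$.

\emph{Case (A).} The function $\dot\gamma$ has at most $M+1$ intervals of
monotonicity, so $\int_I|\ddot\gamma|\le(M+1)\osc_I\dot\gamma$. By equivalence of
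norms on polynomials, for intervals $I\subset I'\subset[0,1]$,
\begin{equation}\label{eq:Markov}
|I|\max_{I'}|\ddot\gamma|\le C(|I'|/|I|)^M\osc_I\dot\gamma .
\end{equation}
Let $\tilde\omega=\dist(k\dot\gamma,\Z)$. Define $L(n)$ as the largest
$\ell\in[1,1/h]$ such that $\tilde\omega\le\ell^{-1/2}$ on
$[t_n-h\ell,t_n+h\ell]\cap[0,1]$, and call $I_n$ this interval. Then $L$ is
$1$-Lipschitz and $|I_n|\ge hL(n)$. Put
$$
o(n)=k\osc_{I_n}\dot\gamma,\qquad \eta=h^{1/2}+\min(\varpi,o).
$$
The number $\omega(n)$ is a value of $\tilde\omega$ on $I_n$. Either $L(n)=1/h$ or
$\max_{I_n}\tilde\omega=\varpi(n)$, which gives (a).

If $L(n)\ge16$, then $k\dot\gamma$ stays close to a single integer on $I_n$, and
$o(n)\le2\varpi(n)$. Thus \eqref{eq:Markov} gives (b). It also gives
$\tilde\omega(t)\le C\varpi(n)\jb{(n-n')/L(n)}^{M+1}$ for $|t-t_{n'}|\le hL(n)$,
whence \eqref{eq:scale}. If $L(n)<16$, then \eqref{eq:scale} is trivial, and (b)
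follows from \eqref{eq:Markov} and $\eta\ge\min(\frac14,o)$.

To prove (c) we may assume $\mathsf P\ne0$. Let $\mathcal Z$ consist of $0$, $1$, the
zeros of $\mathsf P$ in $[0,1]$, and the points where $2k\dot\gamma\in\Z$. It has at
most $Ck$ elements. Let $d=\dist(t_n,\mathcal Z)/h$ and suppose that $d\ge L(n)$. On
$[t_n-hd,t_n+hd]$ the function $\tilde\omega$ is monotone and
$|\tilde\omega'|=k|\ddot\gamma|$. On one half of this interval,
$\tilde\omega\le\tilde\omega(t_n)\le\varpi$. So \eqref{eq:Markov} yields
$o\le C\varpi L/d$. In all cases,
$$
\min(\varpi,o)^2\le\frac{CL}{(L+d)^2}.
$$
Let $n_0$ be an index closest to the point of $\mathcal Z$ which realizes $d$. By
\eqref{eq:scale}, $\jb{(n-n_0)/L(n_0)}\le C\jb{(n-n_0)/L(n)}^{2M+3}$. The last
quantity is therefore at most
$$
\frac C{L(n_0)}\Big\langle\frac{n-n_0}{L(n_0)}\Big\rangle^{-1-1/(2M+3)},
$$
whose sum over $n$ is bounded. Hence $\sum\eta^2\le Ck$.

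\emph{Case (B).} If $kh\ge1$, take $L=\eta=1$. Otherwise take
$\varpi=\max(\omega,(kh)^{1/3})$ and $\eta=h^{1/2}+khL$. Since
$k|\sigma_{n+1}-\sigma_n|\le Ckh\le C\varpi^3$, we get \eqref{eq:scale}, (a) and (b).
By (B), at most $Ck^3r/h$ indices satisfy $\varpi\le r$. Summing over dyadic
$r\ge(kh)^{1/3}$ gives $\sum_n(kh)^2\varpi^{-4}\le Ck^4$.
\end{proof}

For a scale $L$, put
$$
\sv_L(n,y)=L(n)^{-1/2}\jb{y/L(n)}^{-M-3},\qquad \sg_L=\jb y^{-1/2}\sv_L .
$$
The tail and its difference will be bounded by the envelopes
$$
\sv=\sv_1+\sum_{k\in\Z}\jb k^{-2}\big(\sv_{L_k}+\sv_{\sqrt{L_k}}\big),\qquad
\sg=\jb y^{-1/2}\sv .
$$
Note that $\sv\le C\jb y^{-1/2}$, $\sv^2\le C\sg$ and $\int\sg\,dy\le C$. We call
\emph{slow} a sequence $Y_n$ with $|Y_{n+1}-Y_n|\le\eps^2$. We call it \emph{fast}
if its increments have a fixed sign and modulus between $c\eps$ and $C$.

\begin{Lem}\label{lem:env}
Let $L,L'$ be scales.
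\begin{enumerate}[(i)]
\item For convolution in $y$, $\sg_L*\sg_{L'}\le C\sg_{\max(L,L')}$.
\item There is a probability measure $\pi$ on slow sequences such that
$\sg_L(n,y)\lesssim\int\mathbf 1_{|y-Y_n|\le1}\,d\pi(Y)$. The same holds for $\sg$. In
particular, $\sum_n\sg_L(n,Y_n)\lesssim1$ along every fast sequence.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Let $L\le L'$. In $\int\sg_L(y-y')\sg_{L'}(y')dy'$, the part $|y'|\ge|y|/2$ is at
most $C\sg_{L'}(y)$. The rest is at most
$C\sg_L(y)\min(1,|y|/L')^{1/2}\le C\sg_{L'}(y)$.

(ii) For dyadic $r\ge1$, the sequence $\tilde L_r(n)=\max_{n'}(rL(n')-\eps^2|n-n'|)$
is slow. At a maximum point, $|n-n'|\le r\eps^{-2}L(n')$. Hence
$rL\le\tilde L_r\lesssim r^{2M+3}L$ by \eqref{eq:scale}, and
$$
\sg_L\lesssim\sum_rr^{-3/2}\,\frac{\mathbf 1_{|y|\le\tilde L_r}}{(\tilde L_r\jb y)^{1/2}}
\le C\sum_rr^{-3/2}\int_{-1}^1|t|^{-1/2}\,\mathbf 1_{|y-t\tilde L_r|\le1}\,dt .
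\qedhere
$$
\end{proof}

\section{The oscillating tail of a curved shock}\label{sec:tail}

\subsection{Statement and functional setting}

In this section $x\in\R$ is the distance to the shock, measured in cells, and
$0\le n\le n_1\le1/h$. The numerical shock will be displaced by
$B_n=b_0+\dots+b_{n-1}$. For the moment $(b_n)$ is any sequence with
\begin{equation}\label{eq:b}
|b_n|\le\eps^2,\qquad\sum b_n^2\le\eps^{-2}.
\end{equation}
The functions $\bU,F_0,\sv,\sg$ are evaluated at $y=x-B_n$. We put
$X_h=\eps^{-2}h^{-1/2}$, so that $|B_n|\le\eps X_h$.

Let $0\le\mathsf c\le\eps^2/h$ be a smooth function with uniformly bounded
derivatives, such that $\mathsf c=0$ for $x\le X_h$ and $|\mathsf c(x)-x|\le2X_h$ on
$[0,\eps^2/h]$. We define
$$
\su_\pm^n(x)=u\big(t_n,\gamma(t_n)\pm h\,\mathsf c(\pm x)\big),\qquad
\sU^n=\bU(t_n,y)+\sum_\pm\big(\su_\pm^n-u_\pm(t_n)\big),
$$
with $\su_\pm^n=u_\pm(t_n)$ where $\mathsf c(\pm x)=0$. The fields $\su_\pm$ are
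$Ch$-Lipschitz in $(n,x)$, and $\su_\pm-u_\pm=O(\eps^2)$.

A \emph{lattice} is a set $\{(n,x):x+\Gamma_n\in x_0+\Z\}$. Residuals are measured by
$$
\|E\|_\star^2=\sup_{\text{lattices}}\ \sum_{n,x}\frac{|E^n(x)|^2}{\sg(n,y)} .
$$
Since scales are at most $1/h$, we have
$\|h^{1/2}\sg\|_\star+\|h\sv\|_\star\le C$.

\begin{Prop}\label{prop:tail}
If $N$ is large enough, there are functions $v^n$ and $E^n$, depending on $(b_n)$
only through $b_0,\dots,b_{n-1}$, such that $v^0=0$,
$$
v^{n+1}(x-\sigma_n)=\Hh(\sU^n+v^n)(x)-\Hh\sU^n(x)+\Delta F_0(t_n,y)+E^{n+1}(x-\sigma_n),
$$
and $|v|\lesssim\eps^N\sv$, $|\Delta v|\lesssim\eps^N\sg$, $\|E\|_\star\lesssim\eps^N$.
\end{Prop}

Let $(S\varphi)^n=\varphi^{n-1}$, with $\varphi^{-1}=0$. Let $Z=1-S$ and
$(T\varphi)^n(x)=\varphi^n(x+\sigma_n)$. For a field $\su$, put
$G_l=\p_lG(\su,\su(\cdot+1))$ and
\begin{align*}
\Ll[\su]v&=T\big[v-\Delta\big(G_1v+G_2v(\cdot+1)\big)\big],\\
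\Pp[\su]W&=T\big[W-G_1\Delta W-G_2\Delta W(\cdot+1)\big].
\end{align*}
Thus $\Ll$ is the linearized scheme and $\Ll\Delta=\Delta\Pp$. We write
$\Delta^{-1}v=\sum_{j\ge0}v(\cdot-j)$.

We use norms of the type introduced in \cite{Sj}. Let $\psi$ be smooth, even and
supported in $[-4,4]$, with $\sum_k\psi(\cdot-2\pi k)=1$. Let $\Pi_k$ be the Fourier
multiplier in $x$ with symbol $\psi(\cdot-2\pi k)$. If the weight $\mathsf p$ is a
product of powers of $\jb y$ and $\sv$, set
$$
\|\varphi\|_{q,\mathsf p}=\sum_k\jb k^q\Big\|\frac{\Pi_k\varphi}{\mathsf p}\Big\|_{\ell^\infty_nL^\infty_x},
\qquad
\|\varphi\|'_{q,\mathsf p}=\sum_k\jb k^q\Big\|\frac{\Pi_k\varphi}{\mathsf p}\Big\|_{\ell^2_nL^2_x}.
$$
Such weights change at most polynomially under translations, so the $\Pi_k$ are
uniformly bounded on the weighted spaces. We use three elementary rules.
\begin{itemize}
\item The norm of order $q$ is equivalent to the sum of the norms of order $0$ of
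the derivatives of order at most $q$. It is controlled by the weighted $L^\infty$
or $L^2$ norms of the derivatives of order at most $q+2$.
\item H\"older's inequality holds, the weights being multiplied. This is because
$\Pi_k(\Pi_{k_1}\varphi_1\,\Pi_{k_2}\varphi_2)=0$ unless $|k-k_1-k_2|\le1$. Since then
$\jb k^q\le C\jb{k_1}^q+C\jb{k_2}^q$, only one factor at a time needs the order $q$.
\item Composition with a smooth function preserves bounds on $\|\cdot\|_{3,1}$.
Indeed, this norm controls the $C^2$ norm, which controls $\|\cdot\|_{0,1}$, and
one applies the chain rule.
\end{itemize}
The norms for sources, solutions and localized quantities are
\begin{align*}
\|F\|_\Yy&=\|F\|_{3,\sg}+\|ZF\|'_{1,\sqrt\sg},\\
\|v\|_\Xx&=\|v\|_{3,\jb y^{-1/2}}+\|v\|_{1,\sv}+\|\Delta v\|_{0,\sg}+\|Zv\|'_{1,1},\\
[\varphi]&=\|\varphi\|_{3,1}+\|Z\varphi\|'_{1,1}.
\end{align*}
Let $\kappa_1=\frac18\min_t\kappa$ and $\theta=\sech(\kappa_1y)$. By \eqref{eq:b},
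$\|\varphi\|_\Xx+\|\varphi\|_\Yy\lesssim[\theta^{-2}\varphi]$. All the operators
constructed below are \emph{causal}: the output at time $n$ depends only on the
input and on $B$ at times $\le n$.

\subsection{The linear problem away from the layer}

\begin{Lem}\label{lem:far}
Let $\su$ be one of the four fields $\su_\pm$, $u_\pm(t_n)$. There is a linear
operator $\Tt[\su]$ such that $v=\Tt[\su]F$ satisfies
$$
\|v\|_\Xx+[\theta^2\Delta^{-1}v]+\|(1-S\Ll[\su])v-\Delta F\|_\star\lesssim\|F\|_\Yy .
$$
\end{Lem}

\begin{proof}
We propagate the resonant frequencies and solve a stationary equation for the
others.

\emph{Step 1: construction.} Fix $k$, a family $i$ and a source point $(n',x')$.
We use $L,\varpi,\omega,\eta$ from Lemma~\ref{lem:res}. Define the characteristic
$$
Y_{n'}=x',\qquad Y_{n+1}=Y_n+\lambda_i(\hat u_n)-\sigma_n,\qquad\hat u_n=\su^n(Y_n).
$$
Both $Y_n$ and $Y_n-B_n$ are fast, and $c\le\p Y_n/\p x'\le C$. The symbol of
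$\Ll[\hat u_n]$ on $r_i(\hat u_n)$ at the frequency $2\pi k+\zeta$ is
$\tau_ng_n(\zeta)$, where
$$
\tau_n=e^{2\pi\ii k\sigma_n},\qquad
g_n(\zeta)=e^{\ii\sigma_n\zeta}\big(\alpha_ie^{-\ii\zeta}+1-\alpha_i-\beta_i+\beta_ie^{\ii\zeta}\big).
$$
For $|\zeta|\le5$, \eqref{eq:CFL} and $|\lambda_i-\sigma_n|\ge c\eps$ give
\begin{equation}\label{eq:g}
|g_n|\le e^{-c\zeta^2},\qquad c\eps|\zeta|\le|1-g_n|\le C|\zeta|,\qquad
e^{\ii(\lambda_i-\sigma_n)\zeta}g_n=1+O(\zeta^2).
\end{equation}

We need three smooth cutoffs, taken at time $n'$. Let $d(\zeta)$ be
$1-e^{-\ii\zeta}$ times a cutoff equal to $1$ on $[-4,4]$ and supported in $[-5,5]$.
Let $\chi$ be a function of $|\zeta|/\omega$, equal to $1$ on $[\eps^2,\eps^{-2}]$ and
supported in $[\eps^2/2,2\eps^{-2}]$. Let $\phi$ be a function of $\omega/\varpi$, equal
to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,1]$. With $\tau=\tau_{n'}$ and
$g=g_{n'}$, put
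$$
\mathsf M=\phi\,\frac{(1-\chi)d}{1-\tau g}+(1-\phi)\frac d{1-g},\qquad
\mathsf R=\phi\chi d .
$$
Then
\begin{equation}\label{eq:MR}
(1-\tau g)\mathsf M+\mathsf R=d+(1-\phi)(1-\tau)\frac{gd}{1-g},
\end{equation}
and $|(1-\phi)(1-\tau)|\le C\eta$ by Lemma~\ref{lem:res}(a). For $n\ge n'$ define
$$
K=\frac{r_i(\hat u_n)\,l_i(\hat u_{n'})}{2\pi}\int e^{\ii(2\pi k+\zeta)(x-x')}
\Big(\mathbf 1_{n=n'}\mathsf M+\mathsf R\prod_{n'\le l<n}\tau_lg_l\Big)d\zeta .
$$
We write $K=K^{\mathsf M}+K^{\mathsf R}$ and set
$$
v_k^n(x)=\sum_i\sum_{n'\le n}\int K(n,x;n',x')\,\Pi_kF^{n'}(x')\,dx',\qquad
v=\operatorname{Re}\sum_kv_k .
$$
The spectrum of $v_k$ lies in $2\pi k+[-5,5]$.

\emph{Step 2: kernel bounds.} Where $\phi\ne0$ we have $\varpi/4\le\omega\le\varpi$.
Where $\chi\ne1$, \eqref{eq:g} gives $\omega+|\zeta|\lesssim|1-\tau g|$. The derivatives
of $d/(1-g)$ are $\lesssim1$. It follows that
$$
\Big|\p_\zeta^j\Big(\mathsf M-\frac d{1-g}\Big)\Big|\lesssim\varpi(\varpi+|\zeta|)^{-1-j}.
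$$
Put $w=x-Y_n$ and $s=n-n'$. A dyadic decomposition in $\zeta$ gives
\begin{equation}\label{eq:KM}
|K^{\mathsf M}|+\jb w|\Delta K^{\mathsf M}|\lesssim\mathsf N(w):=\sg_1(w)+\sg_{\sqrt L}(w).
\end{equation}
On the support of $\mathsf R$ we have $\varpi\lesssim|\zeta|\lesssim\varpi$. Factor
$e^{-\ii\zeta(Y_n-x')}$ out of $\prod g_l$. By \eqref{eq:g}, the $j$-th derivative of
the remaining product is $\lesssim\varpi^{-j}e^{-cs\zeta^2}$. Integrating by parts, we
get for any fixed $J$ and $l=-1,0,1$
\begin{equation}\label{eq:KR}
|\Delta^lK^{\mathsf R}|\lesssim\varpi^l\,\mathsf K,\qquad
\mathsf K:=\varpi^2\jb{\varpi w}^{-J}\jb{s/L}^{-J}.
\end{equation}
We take $J$ large in terms of $M$. By \eqref{eq:scale}, $L$ and $\varpi$ may be
evaluated here at $n'$ or at $n$.

We claim that $K(n,x;n',x')-K(n-1,x;n'-1,x')$ satisfies
\eqref{eq:KM}--\eqref{eq:KR} with the extra factor
$\eta^*(n')=\eta(n')+\eta(n'-1)$. We examine each ingredient. Powers of $\jb{s/L}$
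are harmless.
\begin{itemize}
\item The two characteristics differ by $O(hs)$, so the states $\hat u$ differ by
$O(h)$. This costs a factor $\lesssim h+hs\varpi\le Ch^{1/2}\jb{s/L}$.
\item The product $\prod\tau_l$ changes by $|\tau_{n-1}-\tau_{n'-1}|$, which is
controlled by Lemma~\ref{lem:res}(b).
\item By the same lemma, $\tau$ and $\omega$ change by $O(\eta^*\varpi^2)$.
\item The number $\phi$ changes by $O(\eta^*+\varpi^2)$. It changes only if
$\eta^*\ge c\varpi$, by Lemma~\ref{lem:res}(a).
\end{itemize}
This proves the claim. It holds as well with $\tau g\mathsf M$ in place of $\mathsf M$.

\emph{Step 3: action on the envelope.} We also denote by $\mathsf K$ the operator
with this kernel. We claim that
\begin{equation}\label{eq:Kg}
\mathsf N*\sg\le C(\sg+\sg_{\sqrt L}),\qquad
\mathsf K\sg\lesssim\jb{y/L}^{-1/2}\min(\varpi,\sv+\sv_L).
\end{equation}
The first bound is Lemma~\ref{lem:env}(i). For the second, let $L'$ be any scale
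and $\bar L=\max(L,L')$. At the source point $y'=x'-B_{n'}$ we have
$\sg_{L'}\le C\sg_{\bar L}+\sg_{L'}\mathbf 1_{|y'|\le L}$. Use $w$ instead of $x'$ as
the variable of integration. For fixed $w$, the sequence $n'\mapsto y'$ is fast and
$|y'-y+w|\le Cs$. Hence
\begin{gather*}
\sv_{\bar L}(n',y')\le C\sv_{\bar L}(n,y)\jb{(|w|+s)/L}^C,\\
\sum_s\jb{s/L}^{-2}\jb{y'}^{-1/2}\lesssim L(L+|y-w|)^{-1/2}.
\end{gather*}
So the first term contributes $\lesssim\jb{y/L}^{-1/2}\sv_{\bar L}$. For the second
term, the sum over $n'$ is $\lesssim1$ by Lemma~\ref{lem:env}(ii), and
$|y|\le L+|w|+Cs$ on its support. It contributes $\lesssim\varpi\jb{y/L}^{-M-4}$.
Summing over the scales which define $\sg$ proves \eqref{eq:Kg}.

For a fixed source point we also have
\begin{equation}\label{eq:Kt}
\sum_n\int\big(\varpi+\varpi^{-1}\jb y^{-2}\big)\mathsf K\,dx\lesssim1 .
\end{equation}
For the second term, one sums first over $n$ at fixed $y$, using that $Y_n-B_n$ is
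fast.

\emph{Step 4: conclusion.} Let $A_k=\sup|\Pi_kF|/\sg$. By
\eqref{eq:KM}--\eqref{eq:Kg},
$$
|v_k|\lesssim A_k\min\big(\jb y^{-1/2},\jb k^2\sv\big),\qquad
|\Delta v_k|\lesssim A_k\jb k^2\sg,\qquad|\Delta^{-1}v_k|\lesssim A_k .
$$
Let $P_k=|Z\Pi_kF|+\eta^*A_k\sg$ and $A_k'=\|P_k/\sqrt\sg\|_{\ell^2L^2}$.
Lemma~\ref{lem:res}(c) gives $\sum\jb kA_k'\le C\|F\|_\Yy$. By Step 2,
$$
|Zv_k|\lesssim\mathsf N*P_k+\mathsf KP_k,\qquad
|Z\Delta^{-1}v_k|\lesssim\int P_k\,dx+\varpi^{-1}\mathsf KP_k .
$$
The Cauchy--Schwarz inequality and \eqref{eq:Kg} give
\begin{equation}\label{eq:CS}
(\mathsf KP_k)^2\lesssim\varpi\,\mathsf K(P_k^2/\sg),\qquad
(\mathsf N*P_k)^2\le C\min(1,\jb k^2\sg)\,\mathsf N*(P_k^2/\sg).
\end{equation}
With \eqref{eq:Kt}, the $\ell^2L^2$ norms of $Zv_k$ and of
$\jb y^{-1}Z\Delta^{-1}v_k$ are $\lesssim A'_k$. Summing over $k$ bounds $\|v\|_\Xx$
and $[\theta^2\Delta^{-1}v]$.

It remains to estimate the residual. Replacing $\Ll[\su]$ by $\Ll[\hat u_n]$, and
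$r_i(\hat u_{n+1})$ by $r_i(\hat u_n)$, changes the kernels by
$O(h)(|K|+\jb w|\Delta K|)$, evaluated at neighboring points. The resulting error
is $\lesssim hA_k\jb k^2\sv$. On the part $K^{\mathsf M}$, write
$1-S\Ll=(1-\Ll)+Z\Ll$. By \eqref{eq:MR} and $\sum_ir_il_i=I$, what remains of
$(1-S\Ll)v_k-\Delta\Pi_kF$ consists of the last term of \eqref{eq:MR}, and of $Z$
applied to the term with symbol $\tau g\mathsf M$. Both are $\lesssim\mathsf N*P_k$. By
\eqref{eq:CS}, $\|\mathsf N*P_k\|_\star\le C\jb kA_k'$.
\end{proof}

\subsection{The linear problem in the layer}

For $n\ge1$ let $\Lambda^n=R(\bU(t_n,y))R(\bU(t_{n-1},y))^{-1}$, and let
$\Lambda_\pm^n$ be its limits as $y\to\pm\infty$. Then $|\Lambda-I|\lesssim h$. This
factor removes the coupling between families caused by the slow variation of the
end states.

\begin{Lem}\label{lem:near}
The solution of $(1-\Lambda S\Pp[\bU])W=F$ satisfies
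$[\theta^2W]\lesssim[\theta^{-2}F]$.
\end{Lem}

\begin{proof}
Let $\sigma'=\sigma_n+b_n=\dot\gamma(t_n)+O(\eps^2)$. In terms of $W_i=l_i(\bU)W$ and
of the variable $y$, the homogeneous equation reads
$$
W_i^{n+1}(y-\sigma')=\sum_{|j|\le1}\sum_kc_{ik}^j(y)\,W_k^n(y+j),
$$
where $c_{ik}^j=l_i(\bU(y-\sigma'))\,C^j\,r_k(\bU(y+j))$ at time $t_n$, with
$C^{-1}=G_1$, $C^0=I-G_1+G_2$ and $C^1=-G_2$. Up to $O(\eps^2e^{-\kappa|y|})$, the
off-diagonal coefficients vanish and the diagonal ones are the positive numbers
$\alpha_i,1-\alpha_i-\beta_i,\beta_i$. Moreover
$$
\sum_jc^j_{pp}=1+(\sigma'-\lambda_p)\,l_p\,\p_y\big(r_p(\bU)\big)+O(\eps^3)=1+O(\eps^3).
$$
Put $\theta_p=\theta$ and $\theta_i=\sqrt\eps\,e^{\pm\kappa_1y}$ for $\pm(i-p)>0$. We
claim that
\begin{equation}\label{eq:super}
\sum_{j,k}|c_{ik}^j(y)|\,\theta_k(y+j)\le(1-c\eps^2)\,\theta_i(y-\sigma').
\end{equation}
For $i\ne p$, the left-hand side minus $\theta_i(y-\sigma')$ equals
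$(\sigma'-\lambda_i)\theta_i'+O(\eps^{3/2})\theta_i\le-c\eps\theta_i$. For $i=p$, by
\eqref{eq:Ubar} it equals
$$
\big[-\rho\kappa_1\tanh(\kappa y)\tanh(\kappa_1y)
+\nu_p\kappa_1^2(2\tanh^2(\kappa_1y)-1)+O(\eps^{5/2})\big]\theta .
$$
Since $\rho=2\nu_p\kappa$ and $\kappa\ge\kappa_1$, the bracket is at most
$-\nu_p\kappa_1^2+O(\eps^{5/2})$. This proves \eqref{eq:super}.

Each step is thus a strict contraction for the norm $\max_i\sup|W_i|/\theta_i$. The
derivatives of the coefficients with respect to $(t,\sigma',y)$ are $\lesssim1$ on the
diagonal and $\lesssim\theta^7$ off it. They define operators of norm $\lesssim1$ on
the same space. Duhamel's formula reads
$$
(\theta^2W)^n(x)=\sum_{s\le n}\sum_{|j|\le s}
k^n_{s,j}(x)\,(\theta^{-2}F)^{n-s}(x+\Gamma_n-\Gamma_{n-s}+j),
$$
and Leibniz's rule gives, for $l\le5$,
$$
|\p_x^lk^n_{s,j}|\lesssim\jb s^{l}(1-c\eps^2)^s\,\theta(y).
$$
Replacing $n$ by $n-1$ changes the arguments of each factor by
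$O(h\jb s+\sum_{n-s-1\le n'<n}|b_{n'}|)$. Hence, for $s<n$, the difference
$k^n_{s,j}-k^{n-1}_{s,j}$ satisfies the same bounds multiplied by $\jb s$ times this
quantity. The argument of $F$ changes by $O(hs)$, which costs one derivative. We
conclude by summing over $s$ and $j$ and using \eqref{eq:b}.
\end{proof}

\subsection{Matching}

Let $\chi_+$ be a smooth function of $\eps y$, equal to $0$ for $\eps y\le-1$ and to
$1$ for $\eps y\ge1$. Let $\chi_-=1-\chi_+$.

\begin{Lem}\label{lem:match}
There is a linear operator $\Tt$ such that
$$
\|\Tt F\|_\Xx+\|(1-S\Ll[\sU])\Tt F-\Delta F\|_\star\lesssim\|F\|_\Yy .
$$
\end{Lem}

\begin{proof}
Let $\|F\|_\Yy=1$. We write $\equiv$ for equality up to a term $E$ with
$\|E\|_\star\lesssim1$. An operator such as
$\mathcal C_\pm=\chi_\pm S\Pp[\su_\pm]-S\Pp[\sU]\chi_\pm$ has a finite stencil. Its
coefficients and their derivatives are $\lesssim\theta^7$, and their time
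differences gain a factor $h+|b_{n-1}|+|b_{n-2}|$. Hence
$[\theta^{-2}\mathcal C_\pm W]\lesssim[\theta^2W]$. We call such operators
\emph{localized}.

\emph{Step 1: waves reaching the layer.} Let $W_\pm=\Delta^{-1}\Tt[\su_\pm]F$ and
$v'=\Delta\sum_\pm\chi_\pm W_\pm$. By Lemma~\ref{lem:far}, $\|v'\|_\Xx\lesssim1$ and
$(1-S\Pp[\su_\pm])W_\pm=F+\Delta^{-1}E_\pm$ with $E_\pm\equiv0$. By the
Cauchy--Schwarz inequality, $\Delta(\chi_\pm\Delta^{-1}E_\pm)\equiv0$. Therefore
$$
(1-S\Ll[\sU])v'\equiv\Delta F-\Delta F',\qquad
F'=-\sum_\pm\mathcal C_\pm W_\pm,\qquad[\theta^{-2}F']\lesssim1 .
$$

\emph{Step 2: waves leaving the layer.} Let $W$ solve
$(1-\Lambda S\Pp[\bU])W=F'$, and put
$$
F_\pm=(1-\Lambda_\pm S\Pp[u_\pm])(\chi_\pm W),\qquad
\tilde v_\pm=\Delta(\chi_\pm W),\qquad\hat v_\pm=\Tt[\su_\pm]F_\pm .
$$
The difference $F_\pm-\chi_\pm F'$ is a localized operator applied to $W$. So
$[\theta^{-2}F_\pm]\lesssim1$ by Lemma~\ref{lem:near}. We claim that on every lattice
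\begin{equation}\label{eq:diff}
\sum_{n,x}\theta\,|\hat v_\pm-\tilde v_\pm|^2\lesssim1 .
\end{equation}

First consider $\mathsf d=\Tt[u_\pm]F_\pm-\tilde v_\pm$. It satisfies
$(1-\Lambda_\pm S\Ll[u_\pm])\mathsf d=E\equiv0$. In the basis $r_i(u_\pm(t_n))$ this
equation is diagonal. The Green function $\mathcal G$ of each component is the
transition probability of a spatially homogeneous random walk with a fast mean.
Apply Lemma~\ref{lem:trans}(i) and Lemma~\ref{lem:env}(ii) to this walk and to its
time reversal. They show that the sum of $\mathcal G\sg$ is $\lesssim1$, whether it is
taken over the final point or over the source point. Hence
$|\mathsf d_i|^2\lesssim\mathcal G(|E|^2/\sg)$ and $\sum\sg|\mathsf d|^2\lesssim1$.

Next we show that $|\Tt[\su_\pm]F_\pm-\Tt[u_\pm]F_\pm|\lesssim h^{1/2}$ for
$|y|\le X_h/4$. This suffices for \eqref{eq:diff}, since $\theta$ is exponentially
small elsewhere. We have $\|F_\pm\|_{3,\sg/\jb y}\lesssim1$, so the sources with
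$|y'|\ge X_h/4$ contribute $\lesssim h^{1/2}$. For the other sources, the two kernels
coincide until the characteristic leaves $[-X_h,X_h]$. After that time,
$|w|\ge X_h/2$ for both. By \eqref{eq:KR} and \eqref{eq:Kg}, their contribution is
$\lesssim\varpi\jb{\varpi X_h}^{-1}\le h^{1/2}$.

\emph{Step 3: gluing.} Put $v''=\sum_\pm(\chi_\pm\hat v_\pm+\chi_\mp\tilde v_\pm)$. The
second terms are localized, so $\|v''\|_\Xx\lesssim1$. For any operators
$\Bb,\Bb_\pm$ and any functions $V_\pm$,
\begin{multline*}
(1-\Bb)\sum_\pm(\chi_\pm V_\pm+\chi_\mp\tilde v_\pm)\\
=\sum_\pm\Big(\chi_\pm(1-\Bb_\pm)V_\pm+(\chi_\pm\Bb_\pm-\Bb\chi_\pm)V_\pm
+(1-\Bb)\chi_\mp\tilde v_\pm\Big).
\end{multline*}
We use this identity with $(\Bb,\Bb_\pm,V_\pm)$ equal to
$(S\Ll[\sU],S\Ll[\su_\pm],\hat v_\pm)$, and then to
$(\Lambda S\Ll[\bU],\Lambda_\pm S\Ll[u_\pm],\tilde v_\pm)$.

In the second case the left-hand side is $(1-\Lambda S\Ll[\bU])\Delta W$, which
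differs from $\Delta F'$ by a term $\lesssim h\theta^5$. In both cases the first term on
the right is $\equiv\chi_\pm\Delta F_\pm$. The operators in the other two terms are
localized, and their coefficients differ by $\lesssim h\theta^6$ from one case to the
other. By \eqref{eq:diff}, we get $(1-S\Ll[\sU])v''\equiv\Delta F'$. We take
$\Tt F=v'+v''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
We have $T[\Hh(\sU+v)-\Hh\sU]=\Ll[\sU]v+\Delta T\mathcal N(v)$. Here $\mathcal N(v)$ is a
quadratic form in $(v,v(\cdot+1))$, whose coefficients are smooth functions of
$\sU$, $v$ and their translates. Define $v$ by
$$
v=\Tt\,ST\big(F_0+\mathcal N(v)\big).
$$
Since $\Tt$ is causal, this is an explicit recursion in $n$.

By Lemma~\ref{lem:profile} and \eqref{eq:b}, $\|F_0\|_\Yy\lesssim\eps^N$. If
$\|v\|_\Xx$ is small, the product rules give
\begin{align*}
\|\mathcal N(v)\|_{3,\sg}&\lesssim\|v\|_{3,\jb y^{-1/2}}\|v\|_{0,\sv},\\
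\|Z\mathcal N(v)\|'_{1,\sqrt\sg}&\lesssim\|v\|_{1,\sv}\|Zv\|'_{1,1}
+\|v\|^2_{1,\sv}\|Z\sU\|'_{1,1/\sqrt\sg}.
\end{align*}
The last factor is $\lesssim1$ by \eqref{eq:b}. The operator $ST$ is bounded for
$\|\cdot\|_\Yy$, because $\sigma_n-\sigma_{n-1}=O(h)$. Let $X(n)$ be the norm $\|v\|_\Xx$
over the times $0,\dots,n$. Then $X(0)=0$ and
$$
X(n+1)\le C\eps^{-C'}\big(\eps^N+X(n)^2\big).
$$
If $N>2C'$, induction gives $X(n)\le2C\eps^{N-C'}$. The bound on $E$ follows from
Lemma~\ref{lem:match}.
\end{proof}

\section{Error estimate using the characteristic energies}\label{sec:error}

\subsection{The reference solution}

For each shock, suppose that we are given numbers $a_n$, $n<n_1$, and at most
$\eps^{-8}$ \emph{exceptional} indices, such that
\begin{equation}\label{eq:a}
|a_n|\le\delta^{1/4},\qquad\sum a_n^2\le\eps^{-2},\qquad
|a_n|\le\eps^2\ \text{ if $n$ is not exceptional}.
\end{equation}
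Put $b_n=0$ if $n$ is exceptional and $b_n=a_n$ otherwise, and let $v$ be given by
Proposition~\ref{prop:tail}. Let $\xi_n=a_0+\dots+a_{n-1}$ and
$y=j-\Gamma_n-\xi_n$. Note that $|\xi_n|\le\eps^{-1}h^{-1/2}$.

Let $u^\pm$ be smooth extensions of $u$ from the two sides of the shock. In the
\emph{strip} $|y|\le\eps^2/(2h)$ we set
$$
U_j^n=\bU(t_n,y)+D_j^n+v^n(y+B_n),\qquad
D_j^n=\sum_\pm\chi_\pm(y)\big(u^\pm(t_n,jh)-u_\pm(t_n)\big).
$$
The strips are disjoint. Outside them we set $U_j^n=u(t_n,jh)$.

For $|y|\le h^{-1/2}$, put $\hat\mu=\rho\kappa\sech^2(\kappa y)$ and
$\mu=\eps^2e^{-\kappa|y|}$. Both vanish elsewhere. Let $\mathsf G$ be the restriction
of $\sg$ to the strip, plus the indicator of the cells within distance $3$ of its
edges. In what follows, the quantities attached to a shock are those of the
nearest one.

\begin{Lem}\label{lem:ref}
If $N$ is large enough,
\begin{align}
U^n_{j\pm1}-U_j^n&=\mp\hat\mu\,r_p(U_j^n)+O(\eps\mu+h+\mathsf k),\label{eq:gradU}\\
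U_j^{n+1}-(\Hh U^n)_j&=a_n\hat\mu\,r_p(U_j^n)
+O\big(\mu(\eps|a_n|+h|\xi_n|)\big)+E'+E''.\label{eq:defect}
\end{align}
Here $0\le\mathsf k\lesssim\eps^N\mathsf G$, and $\sum_n\|E''\|_{\ell^2}\le\delta$. The
term $E'$ vanishes where $\mathsf G$ does, and
$\sum_{n,j}|E'|^2/\mathsf G\lesssim\eps^{2N}$ for each shock.
\end{Lem}

\begin{proof}
The differences of $D$ are $O(h)$, plus $O_u(h^{1/2})$ where $\chi_+$ varies. So
\eqref{eq:gradU} follows from \eqref{eq:Ubar} and Proposition~\ref{prop:tail}.

We next compute the defect of $U^\circ=\bU+D$. Terms $O_u(he^{-\kappa|y|/2})$ in the
strip may be put in $E'$, and terms $O_u(h^2)$ on $O(1/h)$ cells in $E''$. We omit
them. The extensions solve \eqref{eq:P} to infinite order on the shock, so their
truncation error is $O_u(h^2)$ wherever they are used. By Lemma~\ref{lem:profile},
the profile contributes
$$
\bU(y-\dot\gamma-a_n)-\Hh\bU(y)=a_n\hat\mu\,r_p-\Delta F_0+O(\eps\mu|a_n|).
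$$
For $\pm y\ge1/\eps+3$ we have $U^\circ=u^\pm+(\bU-u_\pm)$. The only other contribution
is then the difference of a flux which is bilinear in $\bU-u_\pm$ and $D$. It is
$O(\mu h|\xi_n|)$. For $|y|\le1/\eps+3$ we have $\mu\ge c\eps^2$ and
$$
D=h\xi_n\big(\p_xu_-+\chi_+(\p_xu_+-\p_xu_-)\big)+O_u(h).
$$
There $D$ contributes
$$
h\xi_n\,\chi_+'(y)\,\big(A(u_-)-\dot\gamma-a_n\big)(\p_xu_+-\p_xu_-)+O(\eps^2h|\xi_n|),
$$
which is $O(\mu(\eps|a_n|+h|\xi_n|))$ by \eqref{eq:rho}.

Finally, the tail cancels $-\Delta F_0$, up to four errors.
\begin{itemize}
\item The residual $E$ is evaluated on at most $\eps^{-8}+1$ lattices, because
$\xi_n-B_n$ changes only at exceptional indices. It goes into $E'$.
\item In the strip, $|U^\circ-\sU|\lesssim h^{1/2}$ and
$|\Delta(U^\circ-\sU)|\lesssim h+h^{1/2}\theta$. Also $h\sv\le h^{1/2}\sg$ there.
Replacing $\sU$ by $U^\circ$ thus costs $\lesssim\eps^Nh^{1/2}\sg$, which goes into $E'$.
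\item At the edges of the strip, $|v|\lesssim\eps^Nh^{1/2}$. The cutoff error goes into
$E'$.
\item At an exceptional index, $v^{n+1}$ is translated by $a_n$. This costs
$\lesssim\eps^N$ in $\ell^2$, which goes into $E''$.\qedhere
\end{itemize}
\end{proof}

\subsection{Energy balance for the numerical solution}

We define, recursively in $n$,
$$
z_j^n=R(U_j^n)^{-1}(u_j^n-U_j^n),\qquad
a_n=\frac{\sum_j\hat\mu\,z^n_{p,j}}{\sum_j\hat\mu},
$$
where the sums run over the strip of the shock. An index $n$ is exceptional for
this shock if $\max_j|z_j^n|>\eps^2$. We regard $z_i^2$ as a density with coefficients
$\tilde\alpha_i(U_j,z_j)$ and $\tilde\beta_i(U_{j-1},z_j)$, and we call $\mathsf s_i$ its
source. We write $\bz=(z_{j-1},z_j,z_{j+1})$, $z^\perp=(z_i)_{i\ne p}$ and
$E=|E'|+|E''|$.

\begin{Lem}\label{lem:source}
As long as $z$ is small and \eqref{eq:a} holds,
$$
\mathsf s_i=-Q_i+\mathbf 1_{i=p}\,\hat\mu\,(z_p^2-2az_p)+O(\mathcal R),
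$$
where
\begin{align*}
\mathcal R={}&|\bz||\nabla z|^2+\mathsf b(z)|\nabla z|+(h+\mathsf k)|\bz|^2+E|\bz|+E^2\\
&+\mu\big(|\bz|+|a|+h|\xi|\big)
\big(|z^\perp|+|\nabla z|+|\bz|^2+\eps|\bz|+\eps|a|+h|\xi|\big).
\end{align*}
\end{Lem}

\begin{proof}
Let $\mathcal F=R(\Hh U)^{-1}[\Hh(U+R(U)z)-\Hh U]$ at the cell $j$, and
$H=H(U_j;\bz)$. By \eqref{eq:defect},
$$
z^{n+1}_j=\mathcal F-a\hat\mu\,\mathbf e_p
+O\big(\mu(\eps|a|+|a||\bz|+h|\xi|)+E\big).
$$
The smooth function $\mathcal F-H$ vanishes when $\bz=0$, and also when $U$ is
constant. It is therefore bilinear in $(\nabla U,\bz)$, up to
$O(|\nabla U||\bz|(|\nabla U|+|\bz|))$. In view of \eqref{eq:gradU} and of the form of
$\mathcal R$, we only need the $p$-th component of this bilinear form when
$U_{j\pm1}-U_j=\pm U'$, $U'=-\hat\mu r_p$, and all entries of $\bz$ equal
$z_p\mathbf e_p$. To first order, $\Hh U=U-AU'$ and
$\Hh(U+z_pr_p(U))-\Hh U=z_p(r_p-D(\lambda_pr_p)U')$. So this component is
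$$
z_p\big(-D\lambda_p\,U'+l_p\,Dr_p\,(A-\lambda_p)U'\big)=\hat\mu z_p .
$$

Now apply Lemma~\ref{lem:frozen} at the state $U_j$. The source $\mathsf s_i$ is the
right-hand side of that lemma, plus $(z_{i,j}^{n+1})^2-H_i^2$, plus
$$
\Phi_i(U_j;z_{j-1},z_j)-\Phi_i(U_{j-1};z_{j-1},z_j).
$$
Since $H=z_j+O(|\nabla z|)$, the second of these three terms is
$2\cdot\mathbf 1_{i=p}\hat\mu z_p(z_p-a)+O(\mathcal R)$. Since
$\alpha_p-\beta_p=\lambda_p$, the third is $-\mathbf 1_{i=p}\hat\mu z_p^2+O(\mathcal R)$.
\end{proof}

\begin{Lem}\label{lem:coer}
At each time,
$$
\sum_j\Big(\sum_iQ_i-\hat\mu(z_p^2-2az_p)\Big)\ge c\sum_j\big(|\nabla z|^2+\mu z_p^2\big).
$$
\end{Lem}

\begin{proof}
We have $\sum_iQ_i\ge c|\nabla z|^2$. Consider one shock. By the choice of $a$,
$$
\sum\hat\mu(z_p^2-2az_p)=\sum\hat\mu(z_p-a)^2-a^2\sum\hat\mu .
$$
The first nonzero eigenvalue of the Legendre operator is $2$. With the change of
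variable $\tanh\kappa y$, this gives the inequality used in \cite{KV,KVW}:
$$
\min_{c_0\in\R}\int\rho\kappa\sech^2(\kappa y)(\varphi-c_0)^2dy
\le\frac\rho{2\kappa}\int\varphi'^2dy=\nu_p\int\varphi'^2dy .
$$
We apply it to the continuous function $\varphi$ which is affine on each cell where
$\hat\mu\ne0$, equals $\frac12(z_{p,j}+z_{p,j+1})$ at their interfaces, and is constant
on either side. On such a cell, $|\varphi-z_{p,j}|\le|\nabla z_p|$ and
$\varphi'=\frac12(z_{p,j+1}-z_{p,j-1})$.

Let $\sum'$ denote the sum over $|y|\le h^{-1/2}+2$, where $U=u_-+O(\eps)$. Since
$(\alpha_p+\beta_p)(1-\alpha_p-\beta_p)+4\alpha_p\beta_p=2\nu_p$, we have
$\sum'Q_p\ge(2\nu_p-C\eps)\int\varphi'^2$. Therefore
$$
\sum\hat\mu(z_p-a)^2\le\big(\tfrac54\nu_p+C\eps\big)\int\varphi'^2
+C\eps^2\sideset{}{'}\sum|\nabla z_p|^2\le\frac34\sideset{}{'}\sum Q_p .
$$
Finally $|z_p-a|^2\le C(\eps^{-1}+|y|)\sum'|\nabla z_p|^2$ where $\mu\neq0$. Hence
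$\sum\mu z_p^2\le C\sum'|\nabla z_p|^2+Ca^2\sum\hat\mu$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}

Put
$$
\Ee(n_1)=\|z^0\|_{\ell^2}^2+\sum_{n<n_1}\sum_j
\Big(\sum_i|\mathsf s_i|+|\nabla z|^2+\mu z_p^2\Big),\qquad
\mathcal I(n_1)=h\sum_{n<n_1}\Ee(n).
$$
The quantity $\Ee=\Ee(n_1)$ bounds the masses of the densities $z_i^2$, and
$\|z^n\|^2_{\ell^2}$ for $n\le n_1$. By Lemma~\ref{lem:profile}, $\Ee(0)\le C\delta$.

Assume that $\Ee\le\delta^{1/2}$. We have
\begin{equation}\label{eq:aE}
\eps\sum_na_n^2\le C\Ee,\qquad
\sum_n\|z^n\|_{\ell^\infty}^4\le C\sum_n\|z^n\|^2_{\ell^2}\|\nabla z^n\|_{\ell^2}^2\le C\Ee^2 .
\end{equation}
So \eqref{eq:a} and the bound on the number of exceptional indices hold, with room
for one more step. We now estimate $\sum_{n<n_1}\sum_j\mathcal R$.

\emph{Cubic terms.} Lemma~\ref{lem:trans}(ii) and strict hyperbolicity give
$\sum\mathsf b(z)^2\le C\Ee^2$. The first two terms of $\mathcal R$ thus contribute at most
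$C\Ee^{3/2}$.

\emph{Layer terms.} Apply Lemma~\ref{lem:trans}(i) to $z_i^2$, $i\ne p$, and to the
curves $\Gamma_n+\xi_n+l$ with $|l|\le h^{-1/2}$. Since
$\mu\le\eps^2e^{-c\eps|y|}$, we get
$$
\sum\mu\big(|z^\perp|^2+|\nabla z|^2\big)\le C\delta\Ee,\qquad
\sum\mu\big(|\bz|^2+a^2\big)\le C\Ee .
$$
By \eqref{eq:aE}, $\eps\xi_n^2\le Cn\Ee(n)$, so $\sum\mu h^2\xi^2\le C\mathcal I$. The terms
containing $\mu$ or $h$ therefore contribute at most
$$
C(\delta^{1/2}+\Ee^{1/2})\Ee+C(\Ee\mathcal I)^{1/2}+C\mathcal I .
$$

\emph{Tail terms.} We claim that $\sum\mathsf G|\bz|^2\lesssim\Ee$ for each shock. By
Lemma~\ref{lem:env}(ii), it suffices to bound the sum of $|z|^2$ over
$|y-Y_n|\le3$, for every slow sequence $Y$. After truncation we may assume
$|Y_n|\le\eps^2/h$. For $i\ne p$, the bound is Lemma~\ref{lem:trans}(i).

For $i=p$, the cells with $|y|\le1/\eps+3$ contribute at most $C\eps^{-2}\Ee$, and the
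exceptional times at most $\eps^{-8}\Ee$. For the same reasons, the restrictions of
$z_p^2$ to $\{\pm y>1/\eps,\ n\text{ not exceptional}\}$ are densities of mass
$\lesssim\Ee$. By \eqref{eq:Ubar}, their velocity relative to the curve
$\Gamma_n+\xi_n+Y_n$ is $-\rho\tanh\kappa y+O(\eps^2)$ near this curve. So
Lemma~\ref{lem:trans}(i) applies with $\varsigma=c\eps$, which proves the claim.

By Lemma~\ref{lem:ref}, the terms containing $\mathsf k$ or $E'$ contribute
$\lesssim\eps^N$ for each shock. We now fix $N$ so large that this is at most $\delta$.
The terms containing $E''$ contribute at most $C\delta$.

\emph{Conclusion.} Since
$\|z^0\|^2_{\ell^2}+\sum_{i,n,j}\mathsf s_i=\|z^{n_1}\|^2_{\ell^2}\ge0$,
Lemmas~\ref{lem:source} and~\ref{lem:coer} give
$\sum(|\nabla z|^2+\mu z_p^2)\le C\delta+C\sum\mathcal R$. By Lemma~\ref{lem:source}
again, $\sum|\mathsf s_i|$ satisfies the same bound. For $\delta$ small we obtain
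$$
\Ee(n_1)\le C\delta+Ch\sum_{n<n_1}\Ee(n).
$$
The same holds at all earlier times, so Gronwall's lemma gives
$\Ee(n_1)\le C\delta$.

The scheme can then perform one more step. The defect \eqref{eq:defect} is
$O(\delta)$ in $\ell^2$, so $\Ee(n_1+1)\le C(\Ee(n_1)+\delta)\le\delta^{1/2}$. By
induction, the scheme is defined for $t_n\le1$, and
$$
\sum_j|u_j^n-U_j^n|^2\le C\delta,\qquad h|\xi_n|\le C(\delta h/\eps)^{1/2}.
$$

Let $\tilde u$ be obtained from $u(t_n,\cdot)$ by moving each shock by $h\xi_n$, using
the extensions $u^\pm$. Lemma~\ref{lem:profile} and Proposition~\ref{prop:tail} give
$\sum_j|U_j^n-\tilde u(jh)|^2\le C\delta$. Hence
$\|u^h(t_n)-\tilde u\|_{L^2}\le C\sqrt{\delta h}$ and
$\|u^h(t_n)-\tilde u\|_{L^\infty}\le C\sqrt\delta$. This difference vanishes for
$|x|>M+3$. Finally, $\tilde u-u(t_n)$ is $O(\eps)$ on an interval of length $h|\xi_n|$
next to each shock, and is zero elsewhere. The three estimates of
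Theorem~\ref{thm:main} follow. \qed

\section{Conclusion}

We have shown that the resonances between a weak curved shock and the mesh do not
prevent the convergence of explicit schemes satisfying \eqref{eq:CFL}. The proof
needs no bound on the total variation. It uses the fact that the waves which escape
from the tail have a total energy which stays small, in mesh units, as $h\to0$.

The admissible strength of the shocks depends on $M$, and we do not claim that the
exponent $1/2$ is optimal. We do not know whether the theorem holds for smooth curves
satisfying neither (A) nor (B). Contact discontinuities, the formation and the
interaction of shocks, and the multidimensional setting of \cite{CMS} are not
treated here.

\end{document}
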